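# Cutoff for the Swendsen–Wang dynamics away from criticality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nam and Sly proved cutoff for the Swendsen–Wang dynamics on $(\mathbb Z/n\mathbb Z)^d$ at sufficiently high temperature. They conjectured cutoff at every non-critical temperature, and noted that even an $O(\log n)$ mixing bound was open. We prove the conjecture for the Ising model in every dimension $d\ge2$ and for every Potts model in dimension two. For all other $d,q\ge 3$ we prove it in the whole high-temperature phase and at all sufficiently low temperatures. We also identify the cutoff location. In the ordered phase it is the larger of a spectral term and a new term coming from surviving droplets.

## 1. Introduction

Fix integers $d,q\ge2$ and $0<\beta<\infty$, and put $p=1-e^{-\beta}$. Let $\beta_c$ be the critical point of the $q$-state Potts model on $\mathbb Z^d$. Write $\mathbb T_n=(\mathbb Z/n\mathbb Z)^d$ and $\mathbb T_\infty=\mathbb Z^d$. The Swendsen–Wang (SW) dynamics alternates two half-steps.

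* *Percolation.* Given a colouring $\sigma$, open each monochromatic edge independently with probability $p$, and close all other edges.
* *Colouring.* Given an edge configuration $\omega$, give each cluster, finite or infinite, an independent uniform colour.

The colourings form a chain reversible for the Potts measure. The edge configurations form a chain $P_n$ reversible for the random-cluster measure $\phi_n$. Both chains are positive semidefinite. They have the same spectral gap $\gamma_n$, and their mixing times differ by at most one. We work with $P_n$, and write $t^{(n)}_{\rm mix}(\varepsilon)$ for its worst-case total variation mixing time.

In the regimes below, the infinite-volume random-cluster measure $\phi_\infty$ is unique. Let $\gamma=\gamma_\infty$ be the spectral gap of $P_\infty$ on $L^2(\phi_\infty)$, and set $\lambda=-\log(1-\gamma)$.

**Theorem 1.** *Let $\varepsilon\in(0,1)$.*

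*(a) If $\beta<\beta_c$, then $0<\gamma<1$, $\gamma_n\to\gamma$, and*
$$\lim_{n\to\infty}\frac{t^{(n)}_{\rm mix}(\varepsilon)}{\log n}=\frac{d}{2\lambda}.$$

*(b) Let $\beta>\beta_c$, and suppose that $q=2$, or $d=2$, or $\beta\ge\beta_0(d,q)$. Then $0<\gamma<1$, $\liminf\gamma_n>0$, and*
$$\lim_{n\to\infty}\frac{t^{(n)}_{\rm mix}(\varepsilon)}{\log n}=\max\Big\{\frac{d}{2\lambda},\ \frac{d}{\log\frac{q}{q-1}}\Big\}.$$

*In particular, the dynamics has cutoff in all these cases.*

Part (b) is proved for every $\beta>\beta_c$ satisfying the equilibrium conditions (H1) and (H2) of Section 2. These are expected to hold for all $\beta\neq\beta_c$. So what remains of the conjecture, namely $d,q\ge3$ and $\beta_c<\beta<\beta_0$, reduces to standard questions about the equilibrium measure. We do not determine the cutoff window, nor which term in (b) is larger at a given $\beta$.

### Previous results

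Nam and Sly [NS] proved (a) for sufficiently small $\beta$, with a window of $O(\log\log n)$. They built on work of Lubetzky and Sly [LS] for Glauber dynamics. To my knowledge, theirs was the only cutoff result for SW on a lattice. Blanca and Song [BS] treated the complete graph at low temperature. For related single-site and single-edge chains, see [GaS, YS].

Blanca, Caputo, Parisi, Sinclair and Vigoda [BCPSV] proved $O(\log n)$ mixing on boxes under strong spatial mixing, and also at low temperature in the plane. Strong spatial mixing is known for all $\beta<\beta_c$ when $d=2$ or $q=2$.

For $d\ge3$, two regimes of Theorem 1 were previously covered in full only by polynomial bounds.

* For $q\ge3$ and all $\beta<\beta_c$, the recent results of Blanca, Gheissari, Park and Zhang [BGPZ] give $\gamma_n\ge n^{-o(1)}$, and hence mixing time at most $n^{d+o(1)}$.
* For the Ising model and all $\beta>\beta_c$, Gheissari and Sinclair [GS] obtain $O(n^{2d}\log n)$.

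In these regimes the logarithmic order and the uniform spectral gap are also new, as far as I know.

### Idea of the proof

Outside the perturbative regime, a chain started from an arbitrary configuration can have many huge clusters, and it is then genuinely non-local. Put
$$\rho_*=0\ \text{ if }\beta<\beta_c,\qquad \rho_*=1-1/q\ \text{ if }\beta>\beta_c .$$
The main step (Section 4) shows that, from any start, a very unlikely local event has probability at most $(\rho_*+o(1))^s$ after $s$ steps. The reason is that entropy can fail to dissipate only along interfaces between distinct large clusters. Each interface edge becomes monochromatic with probability at least $1/q$, and the Aizenman–Kesten–Newman argument shows that monochromatic interfaces cannot persist.

Section 5 combines this with the spectral gap to obtain the sharp local rate of convergence. Section 6 passes to the whole torus by an entropy recursion. Section 7 proves the lower bounds.

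## 2. Equilibrium estimates

Distances and diameters are in $\ell^\infty$. The box $\Lambda_k(x)$ of radius $k$ is viewed as an induced subgraph, and $\Lambda_k=\Lambda_k(0)$. For each edge $e$ fix an endpoint $x_e$.

Write $\phi_G^\xi$ for the random-cluster measure with boundary condition $\xi$, where $0$ is free and $1$ is wired. Put $\phi_G=\phi_G^0$, and let $\mu_G$ be the Potts measure. We use the Edwards–Sokal coupling, the domain Markov property, monotonicity in $\xi$, and finite energy; see [G]. Constants $c,C$ may depend on $d,q,\beta$ and on parameters declared fixed.

Given a scale $w$, call a cluster of $\omega|_{\Lambda_w(x)}$ *large* if its diameter is at least $w/2$.

* For $\beta<\beta_c$, the vertex $x$ is *good* if there is no large cluster.
* For $\beta>\beta_c$, it is *good* if there is exactly one large cluster and that cluster touches all $2d$ faces of the box.

Otherwise $x$ is *bad*. Let $\mathrm{Bad}(\Sigma)$ be the number of bad vertices in $\Sigma$. We assume that, for some $c_0>0$ and all large $w$:

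**(H1)** $\phi^1_{\Lambda_w}(\omega_e=1)-\phi^0_{\Lambda_w}(\omega_e=1)\le e^{-c_0w}$ for every edge $e$ at the origin.

**(H2)** $\phi^\xi_{\Lambda_{2w}}(0\text{ is bad})\le e^{-c_0w}$ for every $\xi$.

These conditions hold in all the cases of Theorem 1.

* For $\beta<\beta_c$, both follow from the bound $\phi^1_{\Lambda_k}(0\leftrightarrow\partial\Lambda_k)\le e^{-ck}$ of [DRT].
* For $d=2$ and $\beta>\beta_c$, the dual model is subcritical [BD]. Duality gives (H1). It also gives (H2), since a bad vertex forces a nearby dual path of diameter at least $cw$.
* For $d\ge3$, (H2) is Pisztora's coarse-graining theorem [P, Section 3]. It holds above the slab threshold, which is finite and equals $\beta_c$ when $q=2$ [B]. Condition (H1) holds for $q=2$ by [DGR], and for all $q$ when $\beta$ is large; see [GS, Section 1.1].

Let $\mathcal A_K(e)$ be the event that the endpoints of $e$ lie in distinct clusters of $\omega|_{\Lambda_K(x_e)}$, both of which reach $\partial\Lambda_K(x_e)$. For $K\ge w$, this event forces $x_e$ to be bad.

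**Lemma 2.1.** *Let $F$ be a subgraph, and let $\Sigma$ be a connected vertex set with $\Lambda_w(x)\subset F$ for all $x\in\Sigma$. At most $1+3d\,\mathrm{Bad}(\Sigma)$ clusters of $\omega|_F$ meet $\Sigma$ and have diameter at least $2w$.*

*Proof.* If such a cluster contains a good $x\in\Sigma$, it contains the large cluster at $x$. The large clusters at adjacent good vertices intersect, since each crosses the common part of the two boxes. So each component of the good part of $\Sigma$ meets at most one such cluster. There are at most $1+2d\,\mathrm{Bad}(\Sigma)$ components, and at most $\mathrm{Bad}(\Sigma)$ further clusters contain a bad vertex of $\Sigma$. ∎

Let $b\ge4w$, and let $M$ be the number of clusters of $\omega|_{\Lambda_{a+b}}$ joining $\Lambda_a$ to $\partial\Lambda_{a+b}$. Averaging Lemma 2.1 over the spheres $\partial\Lambda_j$, $a<j\le a+b-w$, gives
$$M\le1+6d\,\mathrm{Bad}(\Lambda_{a+b})/b.\tag{2.1}$$

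The next lemma is a form of Alexander's ratio weak mixing [A].

**Lemma 2.2.** *There is $c>0$ such that, for large $b$, all $a\le e^{cb}$, all $\xi,\xi'$, and every configuration $\eta$ on $\Lambda_a$,*
$$\phi^\xi_{\Lambda_{a+b}}(\eta)\le(1+e^{-cb})\,\phi^{\xi'}_{\Lambda_{a+b}}(\eta).$$

*Proof.* Let $\zeta$ be the configuration on the middle third of the annulus. Call it insulating if at most one of its clusters crosses that third. Given an insulating $\zeta$, the conditional probability of $\eta$ does not depend on the boundary condition. Hence
$$\frac{\phi^\xi(\eta)}{\phi^{\xi'}(\eta)}=\frac{\phi^\xi(\zeta)\,\phi^{\xi'}(\zeta\mid\eta)}{\phi^{\xi'}(\zeta)\,\phi^{\xi}(\zeta\mid\eta)}.$$
The four laws of $\zeta$ on the right lie between those given by the free and wired measures of the annulus. If $c$ is small, (H1) and a monotone coupling put them within $e^{-2cb}$ of each other in total variation. By Lemma 2.1 and (H2) at scale $\lfloor b/20\rfloor$, each gives insulating configurations probability at least $1-e^{-2cb}$. Markov's inequality now gives an insulating $\zeta$ at which their mutual ratios are $1+O(e^{-2cb})$. ∎

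Write $H(\nu\mid\mu)$ for relative entropy; a random variable in the first slot stands for its law. We use three elementary facts.

**(E1)** Let $Z$ be a sum of indicators, split into $m$ classes that are each independent under $\mu$. Then
$$\nu(Z)\le2\mu(Z)+mH(\nu\mid\mu),\qquad \mu(Z)\le2\nu(Z)+2mH(\nu\mid\mu).$$
Suppose instead that there are $N$ indicators, and that any $k$ from one class all equal $1$ with $\mu$-probability at most $\epsilon^k$. Then $\nu(Z)\le2\epsilon N+mH(\nu\mid\mu)$. All three bounds follow by applying $\nu(g)\le H(\nu\mid\mu)+\log\mu(e^g)$ to plus or minus each class sum.

**(E2)** $\nu(B)\log(1/\mu(B))\le H(\nu\mid\mu)+\log2$.

**(E3)** Let $\mu$ be a marginal of a random-cluster measure on $N$ edges. If $X,Y$ are at expected Hamming distance $m$, then for every $w\ge0$,
$$H(X\mid\mu)\le H(Y\mid\mu)+(C+w)m+Ne^{-w}.$$
Indeed, $\log\mu$ is Lipschitz by finite energy. The Shannon entropies of $X$ and $Y$ differ by at most that of $X\oplus Y$. Finally, a Bernoulli$(u)$ variable has entropy at most $(1+w)u+e^{-w}$.

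## 3. Entropy inequalities

### 3.1 Heat-bath sweeps

A heat-bath update of $e$ uses a uniform $U\in[0,1]$. It opens $e$ exactly when $U$ is at most the conditional probability that $e$ is open. This is monotone in the configuration and in the boundary condition. A *sweep* of an edge set updates each of its edges once, in some deterministic order.

Run $k$ sweeps of $\Lambda_k$ on two chains with common uniforms. One is wired and starts all open; the other is free and starts all closed. Let $\psi(k)$ be the largest probability, over sweep orders and edges $e$ at the origin, that they end in disagreement at $e$. These two chains sandwich the restriction of any chain on a larger graph, and $\psi$ is nonincreasing.

The following argument is due to Martinelli and Olivieri [MO]; see also [HS, GS].

**Lemma 3.1.** *$\psi(k)\le e^{-\sqrt k}$ for large $k$.*

*Proof.* Convergence to equilibrium in a fixed box, together with (H1), gives $\psi(k)\to0$. We claim that, for large $j\le k$,
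$$\psi(2k)\le Cj^d\psi(k)^2+e^{-c_0j}.\tag{3.1}$$
After $k$ sweeps, the two chains on $\Lambda_{2k}$ disagree somewhere in $\Lambda_j$ with probability at most $Cj^d\psi(k)$. Given this, a final disagreement at $e$ has probability at most $\psi(k)$.

Otherwise both agree on $\Lambda_j$ with the state $\eta$ of a stationary chain run between them. Let $u^1(\eta)\ge u^0(\eta)$ be the probabilities that $e$ ends open when the remaining sweeps are run in $\Lambda_j$ with wired and free boundary, respectively. Both functions are increasing. So this case contributes at most
$$\mathbb E[u^1(\eta)-u^0(\eta)]\le\phi^1_{\Lambda_j}(u^1)-\phi^0_{\Lambda_j}(u^0)\le e^{-c_0j},$$
by stationarity and (H1). This proves (3.1).

Suppose $\psi(k)\le e^{-y}$, with $y$ large and $y\le c_0k/4$. Taking $j=\lceil2y/c_0\rceil$ gives $\psi(2k)\le e^{-3y/2}$. Iterate, and note that $\log_2(3/2)>1/2$. ∎

### 3.2 Entropy and single-edge conditional entropies

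Let $G$ be a box, or a torus of side larger than $4w+1$, with edge set $E$. Let $\nu$ be a law on $\{0,1\}^E$. Write $a_e$ and $b_e$ for the conditional probabilities that $e$ is open given all other edges, under $\phi_G$ and $\nu$ respectively. With $\mathrm{kl}$ denoting Bernoulli relative entropy, set
$$I_e=\nu[\mathrm{kl}(b_e,a_e)],\qquad I_e^+=\nu[\mathrm{kl}(b_e,a_e)\mathbf 1\{b_e>a_e\}].$$
Let $H_F(\nu)$ be the relative entropy of the $F$-marginals of $\nu$ and $\phi_G$. For $D\subset E$, let $D^\circ$ be the set of edges $e$ such that every edge of $\Lambda_w(x_e)$ lies in $D$.

**Lemma 3.2.** *Let $w$ be large, $C_1=(d+2)^2$, and $\delta=w^{d+1}|E|e^{-\sqrt w}$.*

*(a) $H_{D^\circ}(\nu)\le w^{C_1}\sum_{e\in D}I_e+\delta$.*

*(b) If $\beta<\beta_c$ and $D$ contains the edges of $\Lambda_{2w}(x)$ for all $x\in\Sigma$, then*
$$\nu(\mathrm{Bad}(\Sigma))\le w^{C_1}\sum_{e\in D}I^+_e+\delta.$$

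*(c) If $G$ is a torus and $D$ contains every edge within distance $w^{d+3}$ of $E\setminus F$, then*
$$H_E(\nu)\le H_F(\nu)+w^{C_1}\sum_{e\in D}I_e+w^{C_1}\sum_{e\in E}\nu\big(\omega\setminus e\in\mathcal A_w(e)\big)+\delta.$$

Part (b) is a relative of the shattering–escape dichotomy of [BGPZ]. The proof below tilts the noise, in the spirit of Donsker and Varadhan, so that $\nu$ becomes stationary.

*Proof.* Split $D$ into $Cw^d$ classes such that the boxes $\Lambda_w(x_e)$ within a class are disjoint. Perform $w$ sweeps, class by class. Let $e_1,\dots,e_J$ be the updated edges, and let $\Phi_U$ be the heat-bath map for $\phi_G$ driven by $U\in[0,1]^J$.

Start from $X_0\sim\nu$. At step $j$, with $e=e_j$, open $e$ with probability $b_e$. Then sample $U_j$ uniformly from $[0,a_e]$ if $e$ is open, and from $(a_e,1]$ otherwise. Every $X_j$ has law $\nu$, and $X_J=\Phi_U(X_0)$. By the chain rule,
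$$\mathbb E\,H\big(\mathrm{law}(U\mid X_0)\mid\mathrm{Leb}\big)=\mathcal I:=w\sum_{e\in D}I_e .$$

Let $Z(U)$ count the edges $e\in D^\circ$ at which the two extremal chains in $\Lambda_w(x_e)$ end in disagreement. Each indicator depends only on the uniforms in its own box. So Lemma 3.1 and (E1) give
$$\mathbb EZ\le Cw^d\mathcal I+2|E|e^{-\sqrt w}.$$

In cases (a) and (b), take $F=\emptyset$. Let $Y_0$ agree with $X_0$ on $F$, and resample it from the conditional law under $\phi_G$ elsewhere. Put $Y=\Phi_U(Y_0)$. The chain rule, convexity and data processing give
$$H(Y\mid\phi_G)\le H\big((X_0|_F,U)\mid\phi_G|_F\otimes\mathrm{Leb}\big)\le H_F(\nu)+\mathcal I.$$
By monotonicity, $X_J$ and $Y$ differ on at most $Z$ edges of $D^\circ$. Now (E3) proves (a).

For (c), we also count the disagreements outside $D^\circ$. Suppose the two chains agree on $\Lambda_w(x_{e_j})$ before step $j$, and $X_{j-1}\setminus e_j\notin\mathcal A_w(e_j)$. Then they update $e_j$ in the same way.

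There are $Cw^{d+1}$ rounds of class updates. Tracing back, every final disagreement lies within distance $Cw^{d+2}$ of $E\setminus F$, or of an edge $e_j$ with $X_{j-1}\setminus e_j\in\mathcal A_w(e_j)$. Outside $D^\circ$, only the second is possible. Since $X_{j-1}\sim\nu$, the expected number of these disagreements is at most
$$Cw^{d(d+2)+1}\sum_e\nu\big(\omega\setminus e\in\mathcal A_w(e)\big).$$
Again (E3) applies.

For (b), change the construction when $b_e\le a_e$: take $U_j$ uniform, and open $e$ if $U_j\le b_e$. We still have $X_j\sim\nu$. Now $\mathcal I=w\sum_DI_e^+$ and $X_J\le\Phi_U(X_0)$. Being bad is an increasing event when $\beta<\beta_c$. Hence $X_J$ has at most $Cw^dZ$ more bad vertices in $\Sigma$ than $Y$ does. By (H2) and (E1), the expected number for $Y$ is at most $Cw^d\mathcal I+2|\Sigma|e^{-c_0w}$. ∎

### 3.3 The effect of a percolation half-step

Let $\sigma$ be a random colouring of $G$ with any law. Let $\omega'$ be obtained from it by percolation, and write the law of $\omega'$ as $\nu=f\phi_G$. The entropy lost in this half-step is
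$$\Delta:=H(\sigma\mid\mu_G)-H(\nu\mid\phi_G)=\mathbb E\,H\big(\mathrm{law}(\sigma\mid\omega')\mid\text{uniform colouring of }\omega'\big).$$
For $\omega$ with $e$ closed and $f(\omega)>0$, put $r_e(\omega)=f(\omega\cup e)/f(\omega)$. Define $J_e=\nu[\mathbf 1\{\omega_e=0\}(r_e-1)^2]$.

**Lemma 3.3.** *We have $I_e\le CJ_e$. If $\Lambda_K(x_e)\subset G$ for all $e\in D$, then*
$$\sum_{e\in D}J_e\le CK^d\Delta+C\sum_{e\in D}\mathbb P\big(\omega'\in\mathcal A_K(e)\big),$$
$$\sum_{e\in D}I_e^+\le CK^d\Delta+C\sum_{e\in D}\mathbb P\big(\omega'\in\mathcal A_K(e),\ e\text{ monochromatic}\big).$$

*Proof.* The value $f(\omega)$ is the average of the density of $\sigma$ over uniform colourings of $\omega$. So $r_e=1$ if the endpoints of $e$ are connected in $\omega$. Otherwise,
$$r_e(\omega)=q\,\mathbb P(e\text{ monochromatic}\mid\omega'=\omega)\in[0,q].$$
Also $b_e=a_er_e/(a_er_e+1-a_e)$. Finite energy therefore gives $I_e\le CJ_e$ and $I_e^+\le C\nu[\mathbf 1\{\omega_e=0\}(r_e-1)_+^2]$.

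Fix $\omega$. Consider the edges of $D$ that join distinct clusters and for which $\mathcal A_K(e)$ fails. Each has an endpoint whose cluster lies inside $\Lambda_K(x_e)$. Split these edges into $CK^d$ classes with disjoint boxes.

Under uniform colouring, the edges of one class are monochromatic independently, each with probability $1/q$. By superadditivity of relative entropy and Pinsker's inequality, the sum of $(r_e-1)^2$ over a class is at most $C$ times the conditional relative entropy appearing in $\Delta$.

For the edges where $\mathcal A_K(e)$ holds, use $(r_e-1)^2\le q^2$ and $(r_e-1)_+^2\le q^2\,\mathbb P(e\text{ monochromatic}\mid\omega'=\omega)$. ∎

## 4. Escape from rare local events

**Proposition 4.1.** *Fix $A\ge4$ and $\rho\in(\rho_*,1)$. The following holds for all large integers $s$. Let $a\le s^A$, $n\ge s^{A+1}$ and $h\ge s^4$. Let $B$ be an event depending on $\Lambda_a$, with $\phi_n(B)\le e^{-h}$. Then there are events $B_1,B_2$ depending on $\Lambda_{a+2s^3}$ such that*
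$$P_n\mathbf 1_B\le\rho\mathbf 1_{B_1}+\mathbf 1_{B_2}+e^{-s^2},$$
$$\phi_n(B_1)\le e^{-(1-4s^{-2})h},\qquad\phi_n(B_2)\le e^{-(1+s^{-1/2})h}.$$

*Proof.* Put $b=s^3$, $G=\Lambda_{a+2b}$, $w=\lceil\log^3s\rceil$ and $K=\lfloor s^{1/(4d)}\rfloor$. Fixed powers of $w$ are $s^{o(1)}$, and $\delta\le1$ in Lemma 3.2. By (H2) and (E1), every law $\nu$ on $G$ satisfies
$$\nu(\mathrm{Bad}(\Lambda_{a+b}))\le Cw^dH(\nu\mid\phi_G)+1.\tag{4.1}$$

**Removing the exterior.** For a configuration $\omega$ on $G$, call a cluster *crossing* if it meets both $\Lambda_a$ and $\partial\Lambda_{a+b}$. Let $M(\omega)$ be the number of crossing clusters. A *rule* merges some crossing clusters into groups, and then colours the groups and all other clusters independently and uniformly. Every rule has two properties:

* its density with respect to the usual colouring is at most $q^{M(\omega)}$;
* each edge is monochromatic with probability at least $1/q$.

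Let $u(\omega)$ be the maximum, over rules, of the probability that the subsequent percolation lies in $B$. Among clusters meeting $\Lambda_a$, connections outside $G$ can only merge crossing ones. So $P_n\mathbf 1_B\le u$. Define
$$B_1=\{u>e^{-s^2}\},\qquad B_2=\{u>\rho\}.$$
The first assertion follows.

The probability of $B$ under a rule depends only on the partition of $\Lambda_a$ that the rule induces. Opening an edge outside $\Lambda_{a+b}$ can only reduce the set of available partitions. Hence $u$ is decreasing in those edges. Condition on $\Lambda_{a+b}$, and use monotonicity and Lemma 2.2, to get
$$\phi_n(B_i)\le2\phi_G(B_i).$$
Lemma 2.2 also gives $\phi_G(B)\le e^{-h'}$, where $h'=h-\log2$.

For a nonempty $B_i$, put $g=-\log\phi_G(B_i)$ and sample $\omega\sim\phi_G(\cdot\mid B_i)$. By (2.1) and (4.1),
$$\mathbb E M(\omega)\log q\le s^{-2}g+C.\tag{4.2}$$

**The bound on $B_1$.** Given $\omega$, use an optimal rule followed by percolation, conditioned on ending in $B$. The resulting triple has relative entropy at most $(1+s^{-2})g+C+s^2$ with respect to a stationary step on $G$. It ends in $B$, so this entropy is at least $h'$. Thus $g\ge(1-3s^{-2})h$, which suffices.

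**The bound on $B_2$.** Suppose, for a contradiction, that $g\le(1+2s^{-1/2})h$. Put $\epsilon=(\rho-\rho_*)/2$. Let $S$ be the set of colourings from which percolation lands in $B$ with probability at least $\epsilon$. For $\omega\in B_2$, an optimal rule gives $S$ probability at least $\rho-\epsilon=\rho_*+\epsilon$.

Sample $\sigma$ from that rule conditioned on $S$. Let $\omega'$ be a fresh, unconditioned percolation on $\sigma$, with law $\nu=f\phi_G$. Define
$$\Delta_1=\mathbb E\,H\big(\mathrm{law}(\omega\mid\sigma)\mid\mathrm{law}(\omega'\mid\sigma)\big),\qquad\Delta_2=H(\sigma\mid\mu_G)-H(\nu\mid\phi_G).$$
The relative entropy of $(\omega,\sigma)$ with respect to the Edwards–Sokal measure is
$$\Delta_1+\Delta_2+H(\nu\mid\phi_G)\le(1+s^{-2})g+C\le(1+3s^{-1/2})h,\tag{4.3}$$
by the chain rule and (4.2). In particular, (4.1) bounds the expected number of bad vertices of $\omega'$ in $\Lambda_{a+b}$ by $Cw^dh$.

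*Step 1: little entropy is lost.* We bound the fluctuations of $Z=\log f(\omega')$, as in varentropy arguments [S]. Let $\bar Z$ be the conditional expectation of $Z$ given $\sigma$ and the edges of $\omega'$ outside $\Lambda_a$. The Efron–Stein inequality gives
$$\begin{aligned}\mathbb E(Z-\bar Z)^2&\le C\sum_{e\in\Lambda_a}\mathbb E\big[\mathbf 1\{\omega'_e=1\}\log^2r_e(\omega'\setminus e)\big]\\&\le C\sum_{e\in\Lambda_a}\nu\big[\mathbf 1\{\omega_e=0\}\,r_e\log^2r_e\big]\le Cw^dh.\end{aligned}$$
The last bound uses $r\log^2r\le(r-1)^2$ and Lemma 3.3 at scale $w$.

For $y\ge0$ we have $\mathbb P(\omega'\in B,\ Z\le h'-y)\le e^{-y}$. Under the conditioning that defines $\bar Z$, the event $B$ has probability at least $\epsilon$. Therefore
$$\epsilon\,\mathbb E(h'-\bar Z)_+\le\mathbb E[(h'-\bar Z)_+\mathbf 1_B(\omega')]\le1+\mathbb E|Z-\bar Z|.$$
It follows that $H(\nu\mid\phi_G)=\mathbb E\bar Z\ge h-C\sqrt{w^dh}\ge(1-s^{-1})h$. With (4.3), this gives
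$$K^d(\Delta_1+\Delta_2)\le4s^{-1/4}h.\tag{4.4}$$

*Step 2: monochromatic interfaces are rare.* Let $N^=(\eta,\sigma)$ count the monochromatic edges $e\in\Lambda_{a+3w}$ with $\eta\in\mathcal A_K(e)$. We claim that
$$\mathbb EN^=(\omega',\sigma)\le w^{C}K^{-1/2}h.\tag{4.5}$$
We use the argument of [AKN, GGR], restricted to the region where $\sigma$ is atypical.

Let $\Gamma=\Gamma(\sigma)$ be the set of monochromatic $e\in\Lambda_{a+3w}$ with
$$\mathbb P(x_e\text{ is bad in }\omega'\mid\sigma)\ge e^{-c_0w/2}.$$
Edges outside $\Gamma$ contribute at most $1$ to (4.5).

Take $j$ edges with disjoint boxes $\Lambda_{2w}(x_e)$. By conditional independence given $\sigma$, and (H2), they all lie in $\Gamma$ with $\mu_G$-probability at most $e^{-c_0wj/2}$. So (E1) and (4.3) give $\mathbb E|\Gamma|\le Cw^dh$.

Put $k=\lfloor K/4\rfloor$, and cover the edges of $\Lambda_{a+3w}$ by boxes $\Lambda_k(z)$, $z\in2k\mathbb Z^d$. Use the following notation:

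* $\Gamma_z$ is the set of edges of $\Gamma$ in $\Lambda_k(z)$;
* $v_1,\dots,v_{M_z}$ represent the clusters of $\omega'|_{\Lambda_{2k}(z)}$ that join $\Lambda_k(z)$ to $\partial\Lambda_{2k}(z)$;
* $N_z$ is the number of edges of $\Gamma_z$ that join two of these clusters.

Every $e\in\Gamma_z$ with $\omega'\in\mathcal A_K(e)$ is counted by $N_z$.

For a vertex set $Q$, let $\Gamma_z(Q)$ be the edges of $\Gamma_z$ with an endpoint connected to $Q$ inside $\Lambda_{2k}(z)$. Put $W(Q)=\sum_{e\in\Gamma_z(Q)}(p-\omega'_e)$. An edge joining two of the clusters is closed and belongs to two of the sets $\Gamma_z(\{v_i\})$. Hence
$$pN_z=\sum_{i=1}^{M_z}W(\{v_i\})-W(\partial\Lambda_{2k}(z)).$$

Given $\sigma$, exploring the clusters of a fixed set $Q$ reveals the edges of $\Gamma_z(Q)$ as an initial segment of an i.i.d. Bernoulli$(p)$ sequence. Apply Hoeffding's inequality, with a union bound over the segment length and over $Q$ equal to a singleton or the boundary. Except with probability $CK^{2d}e^{-2w}$, all these sums satisfy $|W(Q)|\le\sqrt{w|\Gamma_z(Q)|}$. On that event, Cauchy–Schwarz gives $N_z\le C\sqrt{wM_z|\Gamma_z|}$.

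Now $N_z=0$ unless $M_z\ge2$. In that case (2.1) gives $M_z\le C\,\mathrm{Bad}(\Lambda_{2k}(z))/K$. Thus
$$N_z\le C\sqrt{w/K}\,\big(\mathrm{Bad}(\Lambda_{2k}(z))+|\Gamma_z|\big).$$
The exceptional events contribute at most $1$ in total. Summing over $z$ and taking expectations proves (4.5).

*Step 3: all interfaces are rare.* Let $N(\eta)$ count all edges $e\in\Lambda_{a+w}$ with $\eta\in\mathcal A_K(e)$. We claim that
$$\mathbb EN(\omega')\le w^C\big(\mathbb EN^=(\omega',\sigma)+K^d(\Delta_1+\Delta_2)+1\big).\tag{4.6}$$

If $\beta<\beta_c$, use $N\le2d\,\mathrm{Bad}(\Lambda_{a+w})$. Then apply Lemma 3.2(b), with $D$ the edge set of $\Lambda_{a+3w}$, and the last bound of Lemma 3.3.

If $\beta>\beta_c$, recall that the rule gives $S$ probability at least $1-1/q+\epsilon$. It also makes each edge monochromatic with probability at least $1/q$. So, given $\omega$, each edge is monochromatic in $\sigma$ with probability at least $\epsilon$. Therefore
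$$\epsilon\,\mathbb EN(\omega)\le\mathbb EN^=(\omega,\sigma).$$
Applying (E1) conditionally on $\sigma$ gives
$$\mathbb EN(\omega')\le2\mathbb EN(\omega)+CK^d\Delta_1,$$
$$\mathbb EN^=(\omega,\sigma)\le2\mathbb EN^=(\omega',\sigma)+CK^d\Delta_1.$$
These three inequalities give (4.6).

*Step 4: the contradiction.* We have $\nu(B)\ge\epsilon$. By (E2), Lemma 3.2(a) and Lemma 3.3,
$$\epsilon h-2\le H_{\Lambda_a}(\nu)\le w^C\big(K^d\Delta_2+\mathbb EN(\omega')\big)+1.$$
By (4.4)–(4.6), the right side is at most $s^{-c}h$. This is impossible for large $s$. ∎

**Proposition 4.2.** *Fix $A>0$ and $\rho\in(\rho_*,1)$. Let $s$ be large, $a\le s^A$ and $n\ge s^{A+6}$. If $B$ depends on $\Lambda_a$ and $\phi_n(B)\le e^{-s^5}$, then $P_n^s(\omega,B)\le\rho^s$ for every $\omega$.*

*Proof.* Choose $\rho'\in(\rho_*,\rho)$, and iterate Proposition 4.1 with parameters $A+5$ and $\rho'$. For a word $v\in\{1,2\}^s$ with $k(v)$ twos, we obtain an event $B_v$ depending on $\Lambda_{a+2s^4}$. These events satisfy
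$$P_n^s\mathbf 1_B\le\sum_v(\rho')^{s-k(v)}\mathbf 1_{B_v}+2^se^{-s^2},$$
$$-\log\phi_n(B_v)\ge s^5(1-4s^{-2})^s(1+s^{-1/2})^{k(v)}.$$
The requirement $h\ge s^4$ holds throughout the iteration.

By finite energy, a nonempty event on this box has probability at least $\exp(-s^C)$. So $B_v=\emptyset$ whenever $k(v)\ge s^{2/3}$. There are $e^{o(s)}$ remaining words, and each has weight at most $(\rho')^{s-s^{2/3}}$. ∎

## 5. The sharp local rate

From now on $n$ is large, $\rho\in(\rho_*,1)$ is fixed, and
$$L=\log n,\quad T=\lfloor L^2\rfloor,\quad w=\lceil L^6\rceil,\quad R=\lceil L^9\rceil,\quad s=\lfloor L^{1/10}\rfloor.$$
A quantity is *negligible* if it is $O(e^{-cL^3})$. Fix $A\ge9$. For $0\le\ell\le L^A$, write
$$\Lambda=\Lambda_\ell,\qquad\Lambda^+=\Lambda_{\ell+R},\qquad\Lambda^{++}=\Lambda_{\ell+2R}.$$
We compare $\mathbb T_n$ with a reference system $\mathbb T_r$, where $L^{A+1}\le r\le\infty$. All estimates are uniform in $r$. By Lemma 2.2, the $\Lambda^{++}$-marginals of $\phi_n$ and $\phi_r$ have ratio negligibly close to $1$.

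Let $(X_t)$ be the edge chain, and let $\sigma_t$ be the colouring between $X_t$ and $X_{t+1}$. For $\beta>\beta_c$, say that a *switch* occurs at $x$ if $x$ is good in both $X_t$ and $X_{t+1}$, but its two large clusters have different colours in $\sigma_t$.

**Lemma 5.1.** *There is a function $\mathrm{fail}(\omega)\in[0,1]$, depending only on $\omega|_{\Lambda^{++}}$, with the following properties for $t\le T$.*

1. *$\phi_r(\mathrm{fail})$ is negligible.*
2. *If chains on $\mathbb T_n$ and $\mathbb T_r$ both start from $\omega$ on $\Lambda^{++}$, then their laws on $\Lambda$ at time $t$ are within $2\,\mathrm{fail}(\omega)$ in total variation.*
3. *Starting from $\omega$, with probability at least $1-\mathrm{fail}(\omega)$ there is no bad vertex and no switch in $\Lambda^+$ up to time $T$.*
4. *Starting from $\omega$ on $\mathbb T_n$, the joint law of $X_t$ on $\Lambda$ and off $\Lambda^+$ is within $3\,\mathrm{fail}(\omega)$ of the product of its marginals.*

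*Proof.* Put $V_j=\Lambda_{\ell+2R-4wj}$. Define a local chain by $Y_0=\omega|_{V_0}$, and obtain $Y_{j+1}$ by performing an SW step in the graph $V_j$ and restricting to $V_{j+1}$. Say that it fails if, by time $T$, some $Y_j$ has a bad vertex $x$ with $\Lambda_w(x)\subset V_j$, or a switch occurs in $\Lambda^+$. Let $\mathrm{fail}(\omega)$ be the probability of failure.

Suppose $Y_j=X_j|_{V_j}$ has no such bad vertex. By Lemma 2.1, at most one of its clusters joins $V_{j+1}$ to $\partial V_j$. So $X_j$ and $Y_j$ induce the same partition of $V_{j+1}$, and their next colourings and percolations can be coupled to agree there. The two chains therefore agree up to and including the first failure. This proves (2) and (3).

For (1), start from $\phi_n$. Bad vertices are controlled by (H2). Given $\sigma_t$, the configurations $X_t$ and $X_{t+1}$ are independent percolations. For a colour $i$, take the edges of colour $i$ from $X_t$ and all other edges from $X_{t+1}$. This hybrid also has law $\phi_n$. A switch at $x$ away from colour $i$ makes $x$ bad in the hybrid. So a switch has probability at most $qe^{-c_0w}$. A union bound proves (1) for $r=n$, and Lemma 2.2 extends it to all $r$.

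For (4), consider the regions
$$V'_j=\Lambda_{\ell+4w(t-j)},\qquad V''_j=\{x:|x|\ge\ell+4w(t+j+1)\},\qquad0\le j\le t.$$
Suppose $X_j$ has no bad vertex in $\Lambda^+$. By Lemma 2.1, its partitions of $V'_{j+1}$ and $V''_{j+1}$ are determined inside $V_j'$ and $V_j''$, respectively. Moreover, at most one cluster meets both regions.

View colours as elements of $\mathbb Z/q\mathbb Z$, and subtract the colour of that cluster. This shows that the sets of monochromatic edges in the two regions are independent given $X_j$. Thus, except with probability $\mathrm{fail}(\omega)$, the two restrictions agree with two independent local chains. Their joint law is within $\mathrm{fail}(\omega)$ of a product law, which implies (4). ∎

By Lemmas 2.2 and 5.1, $\phi_n(fP_ng)\to\phi_\infty(fP_\infty g)$ for local functions $f,g$. So $P_\infty$ is a positive semidefinite self-adjoint contraction of $L^2(\phi_\infty)$. Since local functions are dense,
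$$\limsup_n\gamma_n\le\gamma.\tag{5.1}$$
Also $\gamma<1$. Indeed, $\mathrm{Cov}_{\phi_n}(\omega_e,P_n\omega_e)=p^2\,\mathrm{Var}(\mathbf 1\{e\text{ monochromatic}\})$ is bounded below uniformly in $n$.

Set
$$\theta=\theta_r=\max\{\rho,(1-\gamma_r)^2\}.$$
Let $\mathrm{Hel}(\nu,\mu)=\int(\sqrt{d\nu}-\sqrt{d\mu})^2$. This quantity is jointly convex, and its square root is a metric. It is bounded by the $\chi^2$-divergence and by twice the total variation distance.

**Proposition 5.2.** *For every initial state on $\mathbb T_n$ and every $t\le T$:*

*(a) if $B$ depends on $\Lambda$ and $\phi_n(B)$ is negligible, then $\mathbb P(X_t\in B)\le2\rho^{t-s}$;*

*(b) $\mathrm{Hel}(\mathrm{law}(X_t|_\Lambda),\phi_n|_\Lambda)\le e^{2\sqrt L}\theta^t$;*

*(c) $\mathbb E\,H\big(\mathrm{law}(X_t|_\Lambda\mid X_t\text{ off }\Lambda^+)\,\big|\,\phi_n|_\Lambda\big)\le e^{4\sqrt L}\theta^t$.*

*Proof.* Start from any law, and consider the density of the $\Lambda^{++}$-marginal after $s$ steps. The set where it exceeds $e^{s^5}$ has $\phi_n$-measure at most $e^{-s^5}$. By Proposition 4.2, this set carries mass at most $\rho^s$.

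Split off this mass, run it for $s$ more steps, and repeat. We obtain positive measures with
$$\mathrm{law}(X_t)=\sum_{1\le j\le t/s}\nu_jP_n^{t-js}+\nu_*,$$
where $\nu_*$ has mass at most $\rho^{t-s}$. The $\Lambda^{++}$-marginal of $\nu_j$ has a density $f_j$ with respect to $\phi_r$ satisfying
$$f_j\le2e^{\sqrt L}\rho^{(j-1)s}.$$
By Lemma 5.1(1) and (2), the measures $\nu_jP_n^{t-js}$ and $(f_j\phi_r)P_r^{t-js}$ differ negligibly on $\Lambda$. Taking $r=n$ proves (a).

For (b), put $m_j=\phi_r(f_j)$, omitting terms with $m_j=0$. Let $\tilde\nu$ be $\sum_j(f_j\phi_r)P_r^{t-js}$, completed to a probability measure by a multiple of $\phi_r$. Convexity and the spectral gap give
$$\mathrm{Hel}(\tilde\nu,\phi_r)\le\sum_j\frac{\|P_r^{t-js}f_j-m_j\|_2^2}{m_j}\le\sum_j\theta^{t-js}\|f_j\|_\infty\le2Te^{\sqrt L}\theta^{t-s}.$$
On $\Lambda$, the law of $X_t$ is within $\rho^{t-s}$, plus a negligible error, of $\tilde\nu$. Since $\theta^{-s}\le\rho^{-s}=e^{O(L^{1/10})}$, part (b) follows.

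For (c), let $\tau$ be the first time at which $\mathrm{fail}(X_\tau)\le\phi_n(\mathrm{fail})^{1/2}$. Markov's inequality and part (a), applied on the box $\Lambda^{++}$, give $\mathbb P(\tau>j)\le2\rho^{j-s}$ for $j\le T$.

Let $\eta$ and $\zeta$ be the restrictions of $X_t$ to $\Lambda$ and to the edges off $\Lambda^+$. On $\{\tau\le t\}$, condition on $(\tau,X_\tau)$, and apply Lemma 5.1(4) and part (b). Joint convexity gives, up to a negligible error,
$$\mathrm{Hel}\big(\mathrm{law}(\eta,\zeta),\ \phi_n|_\Lambda\otimes\mathrm{law}(\zeta)\big)\le2\mathbb P(\tau>t)+2e^{2\sqrt L}\sum_{j\le t}\mathbb P(\tau=j)\theta^{t-j}.$$
The left side is therefore at most $e^{3\sqrt L}\theta^t$. It equals $\mathbb E\,\mathrm{Hel}(\mathrm{law}(\eta\mid\zeta),\phi_n|_\Lambda)$.

Finally, $x\log x-x+1\le C(1+\log_+x)(\sqrt x-1)^2$. By finite energy, relative entropy with respect to $\phi_n|_\Lambda$ is thus at most $L^C$ times $\mathrm{Hel}$. ∎

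## 6. The upper bound

Fix an initial state. Let $\nu_t$ be the law of $X_t$, and put $H_t=H(\nu_t\mid\phi_n)$.

By (H2) and finite energy, the event $\{\omega\setminus e\in\mathcal A_w(e)\}$ has negligible $\phi_n$-probability. Proposition 5.2(a) and the Markov property give, for all $t\ge0$,
$$\sum_e\nu_{t+1}\big(\omega\setminus e\in\mathcal A_w(e)\big)\le Cn^d\rho^{(t\wedge T)-s}.\tag{6.1}$$
In Lemma 3.3 we have $\Delta\le H_t-H_{t+1}$ by data processing. Hence
$$\sum_eI_e(\nu_{t+1})\le Cw^d(H_t-H_{t+1})+Cn^d\rho^{(t\wedge T)-s}.\tag{6.2}$$

**Proposition 6.1.** *There is $A=A(d)$ such that, for large $n$, all $L^{A+1}\le r\le\infty$, every initial state, and all $t\le T$,*
$$H_t\le n^de^{5\sqrt L}\theta_r^{\,t}.$$

*Proof.* Take $\ell=w^{C_1+2d+4}$, and choose $A$ with $\ell\le L^A$. Pack boxes $\Lambda_\ell(z_i)$ into $\mathbb T_n$ on a grid of spacing $2\ell+R+1$, leaving one wider gap in each direction if necessary. Let $F$ be the union of their edge sets. Let $D$ be the set of edges within distance $w^{d+3}$ of the complement of $F$. Then $D$ contains at most a fraction $Cw^{d+3}/\ell$ of the edges.

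Reveal the boxes one at a time. Each box $\Lambda_{\ell+R}(z_i)$ avoids all the other $\Lambda_\ell(z_j)$. The chain rule, Lemma 2.2, convexity and Proposition 5.2(c) therefore give, for $t<T$,
$$H_F(\nu_{t+1})\le n^de^{4\sqrt L}\theta^{t}.$$

Apply Lemma 3.2(c) to $\nu_{t+1}$, and average over all translates of $(F,D)$. By (6.1) and (6.2),
$$H_{t+1}\le\frac{Cw^{C_1+2d+3}}{\ell}H_t+2n^de^{4\sqrt L}\theta^t\le\frac\theta2H_t+2n^de^{4\sqrt L}\theta^t.$$
Since $H_0\le Cn^d$, iteration proves the claim. ∎

It remains to show that $\gamma>0$. We compare gaps at different scales, an idea used in [LS].

**Proposition 6.2.** *We have $\gamma>0$ and $\liminf\gamma_n>0$. If $\beta<\beta_c$, then $\gamma_n\to\gamma$.*

*Proof.* Put $\alpha_r=-\log\theta_r$. The standard eigenvalue lower bound on total variation distance, together with Pinsker's inequality, gives
$$(1-\gamma_n)^{2t}\le2\max_{X_0}H_t.\tag{6.3}$$

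We first prove a weak bound. Lemma 3.2(a) with $D=E$, and (6.2), give
$$H_{t+1}\le w^C(H_t-H_{t+1})+1/n\qquad(t\ge T).$$
Hence $H_t\le2/n$ for some $t\le L^C$. By (6.3),
$$\alpha_n\ge(\log n)^{-C}.\tag{6.4}$$

Next, (6.3) and Proposition 6.1 at $t=T$ give
$$\alpha_n\ge\alpha_r-\frac{d+1}{\log n}\qquad\text{whenever }(\log n)^{A+1}\le r\le\infty.\tag{6.5}$$

Take $n_0$ large, and set $n_{k+1}=\lfloor\exp(n_k^{1/(A+1)})\rfloor$. By (6.4) and (6.5),
$$\inf_k\alpha_{n_k}\ge(\log n_0)^{-C}-Cn_0^{-1/(A+1)}>0.$$
Thus $\gamma>0$ by (5.1).

Now (6.5) with $r=\infty$ gives $\liminf\alpha_n\ge\alpha_\infty>0$. If $\beta<\beta_c$, we may choose $\rho<(1-\gamma)^2$. The same inequality then gives $\liminf\gamma_n\ge\gamma$, and (5.1) completes the proof. ∎

Apply Proposition 6.1 with $r=\infty$, and use Pinsker's inequality. For every $\varepsilon\in(0,1)$,
$$\limsup_n\frac{t^{(n)}_{\rm mix}(\varepsilon)}{\log n}\le\frac{d}{\min\{2\lambda,\log(1/\rho)\}}.$$
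Letting $\rho\downarrow\rho_*$ proves the upper bounds in Theorem 1.

## 7. The lower bounds

Choose $m\ge n^d/L^{10d}$ points $z_i\in\mathbb T_n$ such that the boxes $\Lambda_{20R}(z_i)$ are disjoint.

### 7.1 The spectral term

Fix $0<y<1-\gamma$. There is a nonzero local function $g$ with
$$\phi_\infty(g)=0,\qquad|g|\le\tfrac12,\qquad\langle g,P_\infty g\rangle\ge y\|g\|_2^2.$$
Positivity of $P_\infty$ and Jensen's inequality give $\langle g,P_\infty^tg\rangle\ge y^t\|g\|_2^2$. Fix $\ell$ so that $g$ depends on $\Lambda_\ell$, and let $g_i$ be the translate of $g$ to $z_i$.

Start the chain from the law proportional to $\prod_i(1+g_i)\,\phi_n$. By Lemma 2.2, up to a negligible error, the restrictions of $X_0$ to the boxes $\Lambda_{\ell+2R}(z_i)$ are independent. Each is distributed as the corresponding marginal of $(1+g)\phi_\infty$.

Let $t\le T$. By Lemma 5.1(1) and (2), $\mathbb E[g_i(X_t)\mid X_0]$ is a function of the $i$th restriction, up to an error with negligible mean. That function has mean $\langle g,P^t_\infty g\rangle$, again up to a negligible error. By Lemma 5.1(4), the conditional covariances given $X_0$ have negligible mean.

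Hence $\sum_ig_i(X_t)$ has mean at least $cmy^t-1$ and variance at most $m$. Under $\phi_n$, the same sum has mean $o(1)$ and variance at most $m$. By Chebyshev's inequality, the total variation distance tends to $1$ whenever $my^{2t}\to\infty$. Letting $y\uparrow1-\gamma$ gives
$$\liminf_n\frac{t^{(n)}_{\rm mix}(\varepsilon)}{\log n}\ge\frac d{2\lambda}.$$

### 7.2 The droplet term

Let $\beta>\beta_c$. To obtain $X_0$, sample from $\phi_n$ and close all edges leaving the boxes $\Lambda_{3R}(z_i)$. Let $O$ be the complement of the union of the boxes $\Lambda_{6R}(z_i)$. This set is connected.

For $x\in O\cup\{z_1,\dots,z_m\}$, no edge of $\Lambda_{2R}(x)$ has been modified. Apply Lemma 5.1(1) and (3) with $\ell=0$. Except with negligible probability, none of these vertices is bad or has a switch up to time $T$. We describe the process before the first such failure.

By Lemma 2.1, the large clusters at the vertices of $O$ lie in a single *outer* cluster. Every cluster of diameter at least $2w$ that meets $O$ equals this outer cluster. Call droplet $i$ *alive* if, in every colouring so far, the large cluster at $z_i$ has received a colour different from that of the outer cluster.

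The cluster of a living droplet is distinct from the outer cluster. At time zero this holds by construction. At later times, the absence of switches shows that the two clusters have different colours in the preceding colouring. The clusters of two living droplets are also distinct from each other, since a cluster joining them would meet $O$ and would be the outer cluster.

Each living droplet therefore survives the next colouring independently with probability $1-1/q$. Up to a negligible error, the number alive at time $t\le T$ is binomial with parameters $m$ and $(1-1/q)^t$.

Suppose $m(1-1/q)^t\to\infty$. Then, with probability tending to $1$, the configuration $X_t$ has two clusters of diameter at least $2w$. By (H2) and Lemma 2.1, this event has negligible $\phi_n$-probability. Consequently
$$\liminf_n\frac{t^{(n)}_{\rm mix}(\varepsilon)}{\log n}\ge\frac d{\log\frac q{q-1}}.$$
This completes the proof of Theorem 1. ∎

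## References

[AKN] M. Aizenman, H. Kesten, C. Newman, Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation, *Comm. Math. Phys.* 111 (1987).

[A] K. Alexander, On weak mixing in lattice models, *Probab. Theory Related Fields* 110 (1998).

[BD] V. Beffara, H. Duminil-Copin, The self-dual point of the two-dimensional random-cluster model is critical for $q\ge1$, *Probab. Theory Related Fields* 153 (2012).

[BCPSV] A. Blanca, P. Caputo, D. Parisi, A. Sinclair, E. Vigoda, Entropy decay in the Swendsen–Wang dynamics on $\mathbb Z^d$, *Ann. Appl. Probab.* 32 (2022).

[BGPZ] A. Blanca, R. Gheissari, H. Park, X. Zhang, Rapid mixing of Potts Glauber dynamics throughout uniqueness, arXiv:2610.42059.

[BS] A. Blanca, Z. Song, Cutoff for the Swendsen–Wang dynamics on the complete graph, arXiv:2507.20482.

[B] T. Bodineau, Slab percolation for the Ising model, *Probab. Theory Related Fields* 132 (2005).

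[DGR] H. Duminil-Copin, S. Goswami, A. Raoufi, Exponential decay of truncated correlations for the Ising model in any dimension for all but the critical temperature, *Comm. Math. Phys.* 374 (2020).

[DRT] H. Duminil-Copin, A. Raoufi, V. Tassion, Sharp phase transition for the random-cluster and Potts models via decision trees, *Ann. of Math.* 189 (2019).

[GGR] A. Gandolfi, G. Grimmett, L. Russo, On the uniqueness of the infinite cluster in the percolation model, *Comm. Math. Phys.* 114 (1988).

[GaS] S. Ganguly, I. Seo, Information percolation and cutoff for the random-cluster model, *Random Structures Algorithms* 57 (2020).

[GS] R. Gheissari, A. Sinclair, Spatial mixing and the random-cluster dynamics on lattices, arXiv:2207.11195.

[G] G. Grimmett, *The Random-Cluster Model*, Springer, 2006.

[HS] M. Harel, Y. Spinka, Finitary codings for the random-cluster model and other infinite-range monotone models, *Electron. J. Probab.* 27 (2022).

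[LS] E. Lubetzky, A. Sly, Cutoff for the Ising model on the lattice, *Invent. Math.* 191 (2013).

[MO] F. Martinelli, E. Olivieri, Approach to equilibrium of Glauber dynamics in the one phase region I, *Comm. Math. Phys.* 161 (1994).

[NS] D. Nam, A. Sly, Cutoff for the Swendsen–Wang dynamics on the lattice, *Ann. Probab.* 47 (2019).

[P] A. Pisztora, Surface order large deviations for Ising, Potts and percolation models, *Probab. Theory Related Fields* 104 (1996).

[S] J. Salez, Cutoff for non-negatively curved Markov chains, *J. Eur. Math. Soc.* 26 (2024).

[YS] S. Yang, A. Sly, Information percolation and cutoff for Potts Glauber dynamics, arXiv:2608.26259.
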